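\documentclass[11pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\go}{\mathfrak o}
\newcommand{\pka}{\partial_\kappa}
\newcommand{\pb}{\partial_\diamond}
\newcommand{\Norm}[1]{\lVert #1\rVert}
\newcommand{\gp}[2]{\langle #1,#2\rangle}
\newcommand{\calN}{\mathcal N}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{Sublinearly Morse boundaries, bottlenecks and random walks}
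\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every proper geodesic space a complete separable metric space, the
bottleneck boundary, on which quasi-isometries act by bi-Lipschitz homeomorphisms.
It contains every $\kappa$--Morse boundary as a topological subspace.

For every finitely generated acylindrically hyperbolic group and every generating
measure with finite first moment, we show that a $\kappa$--Morse boundary is a model
for the Poisson boundary. The function $\kappa$ is read off from the tail of the
measure, and is logarithmic when the support is finite. For rank-one CAT(0) groups and
mapping class groups, the bottleneck boundary is a model as soon as the measure has
finite entropy and finite logarithmic moment. In this range the random walk can miss
all the $\kappa$--Morse boundaries.
\end{abstract}
\maketitle

\section{Introduction}

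The Gromov boundary of a hyperbolic group is metrizable, is preserved by
quasi-isometries, and describes the asymptotic behaviour of random walks. It is hard to
keep all three properties for other groups. Qing and Rafi \cite{QR} constructed, for
each proper CAT(0) space $X$ and each sublinear function $\kappa$, a metrizable
quasi-isometry invariant $\pka X$, the \emph{$\kappa$--Morse boundary}. In an appendix,
Qing and Tiozzo showed that for $\kappa(t)=\sqrt{t\log t}$ it models the Poisson boundary
of finitely supported random walks on irreducible right-angled Artin groups. The
construction was extended to all proper geodesic spaces in \cite{QRT}.

We strengthen both the invariance theorem and the theorem on random walks. Let $X$ be a
proper geodesic space with base-point $\go$, and write $\Norm x=d(\go,x)$. We regard two
points as close if all quasi-geodesics from $\go$ to either of them, even with large
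constants, pass through a common ball whose radius is a small fraction of its distance
from $\go$. This leads to a metric on $X$. The points added in its completion form the
\emph{bottleneck boundary} $\pb X$.

\begin{introthm}\label{T:A}
For every proper geodesic space $X$, the metric space $\pb X$ is complete and separable.
A quasi-isometry $X\to X'$ of proper geodesic spaces induces a bi-Lipschitz
homeomorphism $\pb X\to\pb X'$.
\end{introthm}

\begin{introthm}\label{T:B}
For every sublinear function $\kappa$, sending a ray to its limit defines a topological
embedding $\pka X\to\pb X$, which commutes with the maps induced by quasi-isometries.
\end{introthm}

Thus a single metric serves for all the $\kappa$--Morse boundaries, and the
homeomorphisms of \cite[Theorem B]{QR} and \cite[Theorem A]{QRT} are bi-Lipschitz for
it, with constants independent of $\kappa$.

We turn to random walks. A \emph{weight} is a continuous, non-decreasing, unbounded
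function $v\colon[0,\infty)\to[1,\infty)$ with $v(s+t)\le v(s)v(t)$. We associate to it
\[
V(t)=\int_0^t v(s)\,ds\qquad\text{and}\qquad \kappa_v=1+V^{-1}.
\]
The function $\kappa_v$ is increasing, concave and sublinear. We write $|g|$ for word
length.

\begin{introthm}\label{T:C}
Let $G$ be a finitely generated acylindrically hyperbolic group, $\mu$ a generating
probability measure on $G$, and $v$ a weight with
$\sum_g\mu(g)V(\epsilon|g|)<\infty$ for some $\epsilon>0$. Put $\kappa=\kappa_v$. For
almost every sample path $(w_n)$ there is a $\kappa$--Morse geodesic ray $b$ in the Cayley
graph with $d(w_n,b)=O(\kappa(n))$, and $\pka G$ is a model for the Poisson boundary of
$(G,\mu)$. In particular, this holds
\begin{enumerate}
\item with $\kappa(t)=1+\log(1+t)$, if $\mu$ has a finite exponential moment;
\item with $\kappa(t)=(1+t)^{1/p}$, if $\mu$ has finite $p$-th moment, $p>1$;
\item with some sublinear $\kappa$, if $\mu$ has finite first moment.
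\end{enumerate}
\end{introthm}

No contraction property of the word metric is assumed, so the theorem applies, for
instance, to $\mathrm{Out}(F_n)$ for $n\ge 2$. When some contraction is available, the new
boundary allows much heavier tails.

\begin{introthm}\label{T:D}
Let $G$ be a finitely generated group with a weakly contracting WPD element
(Definition~\ref{D:contr}). Examples are CAT(0) groups that have a rank-one element and are not
virtually cyclic, and mapping class groups of closed surfaces of genus at least two. Let
$\mu$ be a generating probability measure with $\sum_g\mu(g)\log(1+|g|)<\infty$. Then
almost every sample path converges to a point of $\pb G$. If $\mu$ also has finite
entropy, then $\pb G$ is a model for the Poisson boundary of $(G,\mu)$.
\end{introthm}

The group $\ZZ^2*\ZZ$ shows that neither the logarithm nor the moment condition in
Theorem~\ref{T:C} can be improved in general. It also carries measures satisfying the
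hypotheses of Theorem~\ref{T:D} for which the limit almost surely lies in no
$\kappa$--Morse boundary (Proposition~\ref{P:sharp}). We do not know whether
Theorem~\ref{T:D} holds for all finitely generated acylindrically hyperbolic groups.

\subsection*{History}
Topologies defined by fellow travelling of quasi-geodesics go back to Cashen and Mackay
\cite{CM}. The metrizability theorems of \cite{QR,QRT} do not control the distortion of
boundary maps, and in the recent work of Baik \cite{Baik} on general spaces, visual
metrics on subsets of $\pka X$ appear as a hypothesis. The quasi-redirecting boundary
\cite{QR2} also contains every $\pka X$, along with further Morse-like directions, but it
is constructed under extra assumptions and need not be metrizable.

After \cite{QR}, random walks were shown to converge to sublinearly Morse directions for
mapping class groups, hierarchically hyperbolic groups and relatively hyperbolic groups
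\cite{QRT,NQ}, and for rank-one CAT(0) spaces and Teichm\"uller space \cite{GQR}. Choi
\cite{Choi} treated groups with contracting elements, including mapping class groups,
with rates depending on the moments of $\mu$. All these results rely on contraction in the
space considered. For general acylindrically hyperbolic groups, the closest work is that
of Mathieu and Sisto \cite{MS}, who bound the deviation of sample paths from
quasi-geodesics under an exponential moment. Case (1) of Theorem~\ref{T:C} is close to
their estimates, and the logarithmic tracking in it is essentially theirs. Our two lemmas on
acylindricity are forms of Sisto's geometric separation \cite{Sisto} and of the
superlinear divergence in \cite{MS}; see also \cite{DY}. The hypothesis of
Theorem~\ref{T:shadow} is the persistent shadow condition, which Durham and Zalloum
\cite{DZ} studied in hierarchically hyperbolic spaces. Maximality of our boundaries is
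deduced from \cite{QRT} and \cite{CFFT}. The latter paper needs no moment condition, but
its model is the boundary of an auxiliary hyperbolic space, which depends on a chosen action.

\subsection*{Outline of the paper}
Section 2 collects background. Section 3 constructs $\pb X$ and proves Theorem~\ref{T:A}.
Theorems~\ref{T:B}, \ref{T:C} and \ref{T:D} are proved in Sections 4, 5 and 6. Section 7
contains the examples.

\section{Preliminaries}

\subsection*{Quasi-geodesics}
Throughout, $(X,d)$ is a proper geodesic space, balls $B(z,r)$ are closed, quasi-geodesics
are continuous, and rays start at $\go$. For $k\ge1$, a \emph{$k$--path} is a segment or
ray $\gamma$ starting at $\go$ such that
\[
|s-t|/k-k\le d(\gamma(s),\gamma(t))\le k|s-t|+k .
\]
We write $\gamma_r$ for the first point of $\gamma$ of norm $r$, and $\gamma|_r$ for the
part of $\gamma$ up to that point.

A path is \emph{$\lambda$--tame} if each subpath, with endpoints $x,x'$, has length at most
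$\lambda(d(x,x')+1)$. There is $\lambda=\lambda(k)\ge1$ such that every finite $k$--path is at
Hausdorff distance at most $\lambda$ from a $\lambda$--tame path with the same endpoints
\cite[Lemma III.H.1.11]{BH}. Between vertices of a graph, this can be taken to be an edge path.

The next lemma is a version of the surgeries in \cite[Lemmas 2.5 and 4.3]{QR}.

\begin{lemma}\label{L:surgery}
Let $\gamma$ be a finite $k$--path.
\begin{enumerate}
\item Let $x\in X$ and let $p$ be a point of $\gamma$ nearest to $x$. Following $\gamma$ to
$p$ and then a geodesic $[p,x]$ gives a $3k$--path. All points of $[p,x]$ have norm at
least $\Norm x-d(x,\gamma)$.
\item If $b$ is a geodesic ray and $d(b(t),\gamma)\le t/2$, there is an infinite $3k$--path
that begins with $\gamma|_{t/2}$ and shares a tail with $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a unit speed path from a point $p\in\gamma$ such that $d(c(u),\gamma)\ge u-1$ for
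all $u$. Then $d(c(u),c(u'))\ge|u-u'|-1$, and for $y\in\gamma$,
\[
d(y,p)+u\le d(y,c(u))+2u\le 3d(y,c(u))+2.
\]
Hence following $\gamma$ to $p$ and then $c$ gives a $3k$--path. Taking $c=[p,x]$ proves (1),
the bound on norms being the triangle inequality.

For (2), the $1$--Lipschitz functions $y\mapsto d(y,b(s))-s$ are non-increasing in $s$ and
bounded below by $-\Norm y$, so they converge uniformly on $\gamma$. Choose $R\ge t$ such
that, on $\gamma$, they change by at most $1$ as $s$ ranges over $[R,\infty)$. Let
$p\in\gamma$ be nearest to $b(R)$. Then $c=[p,b(R)]\cup b[R,\infty)$ satisfies
$d(c(u),\gamma)\ge u-1$. Finally $d(p,b(R))\le R-t/2$, so $\Norm p\ge t/2$.
\end{proof}

\subsection*{The $\kappa$--Morse boundary}
Let $\kappa\colon[0,\infty)\to[1,\infty)$ be increasing, concave and sublinear. Then
$\kappa(at)\le a\kappa(t)$ for $a\ge1$. In particular, $t=O(s+1)$ implies
$\kappa(t)=O(\kappa(s))$. Put
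\[
\calN_\kappa(Z,M)=\{x\in X: d(x,Z)\le M\kappa(\Norm x)\}.
\]
A number is \emph{small compared to $r$} if it is at most $r/(2\kappa(r))$.

\begin{definition}[\cite{QR,QRT}]\label{D:Morse}
A quasi-geodesic ray $b$ is \emph{$\kappa$--Morse}, with gauge $m_b(q,Q)\ge\max(q,Q)$, if
for every $r>0$ and every sublinear $\kappa'$ there is $R$ with the following property. If
$\beta$ is a $(q,Q)$--quasi-geodesic ray, $m_b(q,Q)$ is small compared to $r$, and
$d(\beta_R,b)\le\kappa'(R)$, then $\beta|_r\subset\calN_\kappa(b,m_b(q,Q))$.
\end{definition}

Quasi-geodesic rays $\alpha,\beta$ are equivalent if $d(\alpha_r,\beta_r)=o(r)$, and $\pka X$
is the set of classes of $\kappa$--Morse rays. We use the following facts from
\cite[Sections 3 and 4]{QRT}. Each class contains a $\kappa$--Morse geodesic ray $b$, and
\begin{equation}\label{E:class}
\beta\subset\calN_\kappa(b,m_b(q,Q))\quad\text{for every $(q,Q)$--quasi-geodesic ray }\beta\in[b].
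\end{equation}
The space $\pka X$ is Hausdorff, and the following sets $\calU(b,r)$ form a neighbourhood
basis at $[b]$. A class lies in $\calU(b,r)$ if each $(q,Q)$--quasi-geodesic ray $\alpha$ in
it, with $m_b(q,Q)$ small compared to $r$, satisfies
$\alpha|_r\subset\calN_\kappa(b,m_b(q,Q))$.

\subsection*{Actions on hyperbolic spaces}
Let $G$ act by isometries on a geodesic hyperbolic space $Y$ with base-point $y_0$. The
action is \emph{non-elementary} if there are two loxodromic elements with disjoint fixed
sets in $\partial Y$. It is \emph{acylindrical} if for every $\epsilon$ there are
$R(\epsilon)$ and $N(\epsilon)$ such that any two points at distance at least $R(\epsilon)$ are
both moved at most $\epsilon$ by at most $N(\epsilon)$ elements. A group with a
non-elementary acylindrical action is \emph{acylindrically hyperbolic} \cite{Osin}. A
loxodromic $h$ is \emph{WPD} if for every $\epsilon$ there is $n$ such that only finitely many
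elements move both $y_0$ and $h^ny_0$ at most $\epsilon$.

When $G$ is finitely generated, $X$ denotes a Cayley graph for a finite generating set, with
$\go=1$. Extend the orbit map over edges to $\pi\colon X\to Y$, and rescale $Y$ so that $\pi$
is $1$--Lipschitz. For $x,x'\in X$ write $d_Y(x,x')$ for the distance of their images, and
$(x\cdot x')$ for the Gromov product of their images at $y_0$. For a unit speed geodesic
segment $\sigma$ in $Y$, parametrized from $0$, let $f_\sigma(x)$ be the parameter of a point of
$\sigma$ nearest to $\pi(x)$. By hyperbolicity there is $\delta\ge1$ such that:
\begin{itemize}
\item[(Y1)] $|f_\sigma(x)-f_\sigma(x')|\le d_Y(x,x')+\delta$;
\item[(Y2)] if $f_\sigma(x)+\delta\le u\le f_\sigma(x')-\delta$, every geodesic
$[\pi(x),\pi(x')]$ passes within $\delta$ of $\sigma(u)$;
\item[(Y3)] if $\sigma$ joins $y_0$ to $\pi(x')$, then $|f_\sigma(x)-(x\cdot x')|\le\delta$.
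\end{itemize}

\subsection*{Random walks}
A probability measure $\mu$ on $G$ is \emph{generating} if its support generates $G$ as a
semigroup. The random walk is $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law
$\mu$. A boundary is a \emph{model for the Poisson boundary} if almost every sample path
converges to a point of it, and the limit generates, modulo null sets, the
$\sigma$--algebra of events invariant under the time shift $(w_n)\mapsto(w_{n+1})$.

\begin{theorem}\label{T:known}
Let a countable group $G$ act non-elementarily on $Y$, and let $\mu$ be generating.
\begin{enumerate}
\item \cite[Theorem 1.1]{Gou} There is $a>0$ such that
$\PP(d_Y(y_0,w_ny_0)\le an)\le e^{-an}$ for all $n$.
\item \cite[Theorem 1.1]{MT} If $Y$ is separable, then $w_ny_0$ converges almost surely to a
point of $\partial Y$, and the law of the limit has no atoms.
\item \cite[Theorem 1.2]{CFFT} If moreover $G$ has a loxodromic WPD element and $\mu$ has
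finite entropy, then $\partial Y$ is a model for the Poisson boundary.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem B]{QRT}}]\label{T:criterion}
Let $G$ be finitely generated and non-amenable, and let $\mu$ be generating with finite first
moment. Suppose that for almost every sample path there is a $\kappa$--Morse geodesic ray $b$
in $X$ with $d(w_n,b)=o(n)$. Then $\pka X$ is a model for the Poisson boundary.
\end{theorem}

\section{The bottleneck boundary}

\begin{definition}
For $k\ge1$ and $z\in X$, let $\calS_k(z)$ be the set of $x\in X$ such that every $k$--path
ending at $x$ meets $B(z,\Norm z/k)$. Define
\[
\gp xy=\sup\Big(\{1\}\cup\big\{k\ge1: x,y\in\calS_k(z)\text{ for some $z$ with }\Norm z\ge k\big\}\Big).
\]
\end{definition}

The sets $\calS_k(z)$ shrink as $k$ grows. Testing with a geodesic $[\go,x]$ gives the first
estimate below, and taking $z=x$ gives the second:
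\begin{equation}\label{E:basic}
\gp xy\le\Norm x+1,\qquad \gp xy\ge\frac{\Norm x}{\max(1,d(x,y))}.
\end{equation}
The key observation is that sets $\calS_k(z)$ which intersect are almost nested.

\begin{lemma}\label{L:nest}
Let $k\ge20$ and $\Norm z\le\Norm{z'}$. If $\calS_k(z)\cap\calS_k(z')\neq\emptyset$, then
$\calS_k(z')\subset\calS_{k/20}(z)$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/k$, $r=\Norm z$ and $r'=\Norm{z'}$, and let $x$ lie in the intersection. A
geodesic $[\go,x]$ contains points $u\in B(z,\epsilon r)$ and $u'\in B(z',\epsilon r')$. Let
$\gamma$ be a $(k/20)$--path ending in $\calS_k(z')$. It contains a point
$y\in B(z',\epsilon r')$, so
\[
d(x,\gamma)\le d(x,u')+2\epsilon r'\le\Norm x-(1-3\epsilon)r'.
\]
By Lemma~\ref{L:surgery}(1), there is a $k$--path to $x$ made of an initial part of $\gamma$
and a geodesic whose points have norm at least $(1-3\epsilon)r'$. This path meets
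$B(z,\epsilon r)$. If it does so along $\gamma$, we are done. Otherwise
$(1-3\epsilon)r'\le(1+\epsilon)r$, so $r'\le(1+5\epsilon)r\le2r$. Since $u$ and $u'$ lie on one
geodesic from $\go$, we have $d(u,u')\le r'-r+\epsilon r+\epsilon r'$. Therefore
\[
d(y,z)\le 2\epsilon r'+d(u',u)+\epsilon r\le 13\epsilon r,
\]
and again $\gamma$ meets $B(z,20\epsilon r)$.
\end{proof}

It follows that, for all $x,y,w\in X$,
\begin{equation}\label{E:ultra}
\gp xy\ge\tfrac1{20}\min\big(\gp xw,\gp wy\big).
\end{equation}
Indeed, this is trivial if the minimum is at most $20$. If it exceeds $k\ge20$, there are
$z,z'$ of norm at least $k$ with $x,w\in\calS_k(z)$ and $w,y\in\calS_k(z')$. By symmetry we may
assume $\Norm z\le\Norm{z'}$, and then $x,y\in\calS_{k/20}(z)$.

Thus $\log\gp xy$ obeys Gromov's inequality in every proper geodesic space, and we can imitate
the construction of visual metrics. Put $\rho(x,y)=\gp xy^{-1/5}$ for $x\ne y$, and
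$\rho(x,x)=0$. As $20<2^5$, we have $\rho(x,y)\le2\max(\rho(x,w),\rho(w,y))$. Frink's lemma
\cite{Frink} says that, under this inequality, the infimum $D(x,y)$ of
$\sum\rho(x_i,x_{i+1})$ over finite chains from $x$ to $y$ is a metric with
\begin{equation}\label{E:Frink}
\rho/4\le D\le\rho .
\end{equation}

\begin{definition}
Let $\widehat X$ be the completion of $(X,D)$. The \emph{bottleneck boundary} is
$\pb X=\widehat X\setminus X$, with the metric $D$.
\end{definition}

By \eqref{E:basic} and \eqref{E:Frink}, a sequence $(x_n)$ in $X$ converges to a point of
$\pb X$ exactly when $\gp{x_n}{x_m}\to\infty$ as $n,m\to\infty$. This forces
$\Norm{x_n}\to\infty$. Two such sequences have the same limit exactly when
$\gp{x_n}{y_n}\to\infty$.

\begin{proof}[Proof of Theorem~\ref{T:A}]
By the first estimate in \eqref{E:basic}, each point of $X$ is isolated in $\widehat X$. So
$\pb X$ is closed, hence complete. By the second, $\pb X$ lies in the $D$--closure of any
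countable $d$--dense subset of $X$. So it is separable.

Let $\Phi\colon X\to X'$ be a quasi-isometry with quasi-inverse $\Psi$. The constants $C_i\ge1$
below depend only on the constants of these maps and on $d(\Phi(\go),\go')$. Suppose
$x\in\calS_k(z)$, where $\Norm z\ge k$ and $k$ is large in terms of the same data. Then
$\Phi(x)\ne\go'$ and $\Norm{\Phi(z)}\ge\Norm z/C_1$.

Let $\gamma'$ be a $k'$--path ending at $\Phi(x)$. Cut it into arcs of diameter at most $1$ and
apply $\Psi$ to their endpoints. Replace the first and last of the resulting points by $\go$ and
$x$, and join consecutive points by geodesics, keeping the parameter intervals. We obtain a path
$\gamma$ from $\go$ to $x$ with $d(\gamma(t),\Psi\gamma'(t))\le C_2$ for all $t$, so $\gamma$ is a
$C_3k'$--path. If $C_3k'\le k$, then $\gamma$ meets $B(z,\Norm z/k)$. Since $\Norm z/k\ge1$, it
follows that $\gamma'$ meets $B(\Phi(z),C_4\Norm{\Phi(z)}/k)$. With $C_5=\max(C_1,C_3,C_4)$ we get
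$\Phi(x)\in\calS_{k/C_5}(\Phi(z))$ and $\Norm{\Phi(z)}\ge k/C_5$. Enlarging the constant to cover
bounded $k$, we conclude that
\[
\gp{\Phi(x)}{\Phi(y)}\ge\gp xy/C_6\qquad\text{for all }x,y\in X.
\]
Hence $\Phi$ is Lipschitz for $D$ and induces a Lipschitz map $\pb X\to\pb X'$. The same holds
for $\Psi$. The compositions are at bounded distance from the identity, so by \eqref{E:basic}
they induce the identity on the boundaries.
\end{proof}

In particular, for a finitely generated group $G$, the space $\pb G$ is well defined up to
bi-Lipschitz homeomorphism, and $G$ acts on it by bi-Lipschitz maps.

\section{The $\kappa$--Morse boundaries as subspaces}

Fix a $\kappa$--Morse geodesic ray $b$ and put $M_k=m_b(3k,3k)$. By Lemma~\ref{L:surgery}(2) and
\eqref{E:class}, every $k$--path $\gamma$ satisfies
\begin{equation}\label{E:follow}
d(b(t),\gamma)\le t/2\quad\Longrightarrow\quad\gamma|_{t/2}\subset\calN_\kappa(b,M_k).
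\end{equation}
Choose $s_k\ge k$ with $2M_k\kappa(s_k)\le s_k/k$. A point $y$ of norm $s$ satisfies
$d(y,b(s))\le2d(y,b)$. Therefore
\begin{equation}\label{E:hit}
\gamma|_{s_k}\subset\calN_\kappa(b,M_k)\quad\Longrightarrow\quad
\gamma\text{ meets }B(b(s_k),s_k/k).
\end{equation}

\begin{lemma}\label{L:limit}
If $\Norm x\ge3s_k$ and $d(x,b)\le\Norm x/3$, then $x\in\calS_k(b(s_k))$. Consequently all rays
in $[b]$ converge to one point $\iota[b]\in\pb X$.
\end{lemma}

\begin{proof}
A point $b(t)$ nearest to $x$ has $t\ge2\Norm x/3\ge2s_k$, so $d(x,b(t))\le t/2$. Apply
\eqref{E:follow} and \eqref{E:hit}. The second assertion follows from the first and
\eqref{E:class}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
We first show that $\iota$ is continuous at $[b]$. Let $[a]\in\calU(b,s_k)$, with $a$ geodesic,
and let $\gamma$ be a $k$--path ending at $a(t)$, where $t\ge3s_k$. By Lemma~\ref{L:surgery}(2),
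$\gamma|_{s_k}$ begins an infinite $3k$--path in $[a]$. As $M_k$ is small compared to $s_k$, we get
$\gamma|_{s_k}\subset\calN_\kappa(b,M_k)$. By \eqref{E:hit} and Lemma~\ref{L:limit}, both $a(t)$ and
$b(t)$ lie in $\calS_k(b(s_k))$. Hence $D(\iota[a],\iota[b])\le k^{-1/5}$.

Conversely, let $r\ge1$. Take $R$ from Definition~\ref{D:Morse} for $r$ and $\kappa'=M_r\kappa$,
and put $k=\max(r,5,3R)$. We claim that
\[
D(\iota[a],\iota[b])<\tfrac14k^{-1/5}\quad\Longrightarrow\quad[a]\in\calU(b,r).
\]
Let $\alpha\in[a]$ be a $(q,Q)$--quasi-geodesic ray with $m_b(q,Q)$ small compared to $r$. Then
$q,Q\le r$, so $\alpha$ is an $r$--path. For large $t$ we have $\gp{\alpha(t)}{b(t)}>k$. So there
is $z$ with $\Norm z\ge k$ such that both $\alpha$ and $b$ meet $B(z,\Norm z/5)$. If $b(t')$ is in
this ball, then
\[
t'\ge\tfrac45\Norm z\ge2R\qquad\text{and}\qquad d(b(t'),\alpha)\le\tfrac25\Norm z\le t'/2 .
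\]
By \eqref{E:follow}, $d(\alpha_R,b)\le\kappa'(R)$. The choice of $R$ gives
$\alpha|_r\subset\calN_\kappa(b,m_b(q,Q))$, proving the claim.

As $\pka X$ is Hausdorff, the claim shows that $\iota$ is injective with continuous inverse. On
either boundary, a quasi-isometry $\Phi$ sends the point defined by $b$ to the point defined by
$\Phi\circ b$. So $\iota$ commutes with the induced maps.
\end{proof}

\begin{remark}
If $X$ is hyperbolic, then $\pb X$ is the Gromov boundary. Indeed, a sequence tending to infinity
has a subsequence $(x_n)$ converging to the endpoint of a geodesic ray $b$. Given $k$, the Morse
lemma yields $s\ge k$ such that $x_n,b(n)\in\calS_k(b(s))$ for large $n$. So $\iota$ is onto.
\end{remark}

\section{Acylindrically hyperbolic groups}

In this section $G$ is finitely generated and acts acylindrically and non-elementarily on $Y$.

\subsection*{Paths with the same shadow}
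The first lemma is geometric separation \cite{Sisto}, in the form we need.

\begin{lemma}\label{L:separation}
There are a constant $K$ and a function $F$ with the following property. Let $\sigma$ be a
geodesic segment in $Y$, and suppose that for $i=1,2$,
\[
f_\sigma(x_i)\le u,\qquad f_\sigma(x_i')\ge u+K,\qquad d(x_i,x_i')\le T.
\]
Then $d(x_1,x_2)\le F(T)$.
\end{lemma}

\begin{proof}
Put $K=R(8\delta)+10\delta$. Move the four points to nearest vertices, which changes $f_\sigma$ by
at most $2\delta$. By (Y2), every geodesic $[\pi(x_i),\pi(x_i')]$ passes within $\delta$ of both
$y_1=\sigma(u+3\delta)$ and $y_2=\sigma(u+K-3\delta)$. Choose a geodesic $[y_0,gy_0]$ for each $g$
with $|g|\le T+1$, and a finite $\delta$--dense subset $P$ of their union. Each $x_i^{-1}y_j$ is
within $2\delta$ of some $p_{ij}\in P$. So $g=x_2^{-1}x_1$ satisfies
\[
d_Y(gp_{1j},p_{2j})\le4\delta\quad(j=1,2),\qquad\text{where }d_Y(p_{11},p_{12})\ge R(8\delta).
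\]
If $g$ and $g'$ satisfy this for the same $p_{ij}$, then $g^{-1}g'$ moves $p_{11}$ and $p_{12}$ at
most $8\delta$. By acylindricity, $g$ lies in a finite set depending only on $T$.
\end{proof}

\begin{lemma}\label{L:meet}
For every $A\ge1$ there is $B\ge1$ with the following property. Let $\ell\ge B$, and for $i=1,2$
let $\alpha_i$ be a path in $X$ from $x_i$ to $x_i'$ of length at most $A\ell$. If
\[
d_Y(x_1,x_1')\ge\ell,\qquad d_Y(x_1,x_2)\le\ell/4,\qquad d_Y(x_1',x_2')\le\ell/4,
\]
then some point of $\alpha_1$ is at distance less than $B$ from $\alpha_2$ in $X$.
\end{lemma}

\begin{proof}
Put $K'=K+2\delta$ and $B=\max(12K',F(8AK')+1)$. Let $\sigma$ be a geodesic from $\pi(x_1)$ to
$\pi(x_1')$. By (Y1), $f_\sigma(x_i)\le\ell/3$ and $f_\sigma(x_i')\ge2\ell/3$. Put
$N=\lfloor\ell/(3K')\rfloor\ge\ell/(4K')$, and $u_j=\ell/3+jK'$ for $0\le j\le N$. Mark finitely many
points along $\alpha_i$, including its endpoints, with consecutive ones at distance at most $1$. Let
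$x_{i,j}$ be the first marked point with $f_\sigma\ge u_j$. By (Y1),
$f_\sigma(x_{i,j})\le u_j+2\delta$. These points occur in order, so
\[
\sum_{j<N}\big(d(x_{1,j},x_{1,j+1})+d(x_{2,j},x_{2,j+1})\big)\le2A\ell .
\]
Some term is at most $8AK'$. Apply Lemma~\ref{L:separation} to it, with $u=u_j+2\delta$.
\end{proof}

\begin{theorem}\label{T:shadow}
Let $\eta\colon[0,\infty)\to X$ be $1$--Lipschitz with $\eta(0)=\go$. Suppose there are
$c\in(0,1]$ and $C_0$ such that
\begin{equation}\label{E:shadow}
d_Y(\eta(s),\eta(t))\ge c(t-s)-C_0\kappa(t)\qquad\text{for all }0\le s\le t.
\end{equation}
Then there is a $\kappa$--Morse geodesic ray $b$ with $d(\eta(t),b)=O(\kappa(t))$.
\end{theorem}

\begin{proof}
Let $\gamma$ be a $k$--path ending at $\eta(T)$. We first prove the following, with implied constants
that depend on $k$ but not on $\gamma$ or $T$.
\begin{itemize}
\item[(a)] Each $y\in\gamma$ is within $O(\kappa(t))$ of some $\eta(t)$ with
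$\kappa(t)=O(\kappa(\Norm y))$.
\item[(b)] Each $\eta(t)$ with $t\le T$ is within $O(\kappa(t))$ of $\gamma$.
\end{itemize}
We may replace $\gamma$ by a $\lambda$--tame path, where $\lambda=\lambda(k)$. Take $B$ from
Lemma~\ref{L:meet} for $A=4\lambda/c$.

\begin{claim*}
Let $\gamma_0$ be a subpath of $\gamma$ which is a single point or stays at distance at least $B$ from
$\eta[0,T]$. Suppose its endpoints are, in either order, within $B$ of $\eta(s)$ and $\eta(t)$, where
$s\le t\le T$. Then $t-s$ and the length of $\gamma_0$ are $O(\kappa(t))$.
\end{claim*}

Put $L=t-s$. The length of $\gamma_0$ is at most $\lambda(L+2B+1)$, so it suffices to show that
$cL<\max(8B,2C_0\kappa(t))$. If not, put $\ell=cL/2\ge4B$. By \eqref{E:shadow},
$d_Y(\eta(s),\eta(t))\ge\ell$, and in particular $\gamma_0$ is not a point. Both $\eta[s,t]$ and
$\gamma_0$ have length at most $2\lambda L=A\ell$. By Lemma~\ref{L:meet} they come closer than $B$ to
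each other. This contradiction proves the claim.

For (a), if $d(y,\eta[0,T])>B$, apply the claim to the closure of the maximal open subpath around $y$ on
which this inequality holds. In all cases we get $t$ with $d(y,\eta(t))=O(\kappa(t))$. Then
$\Norm y\ge ct-O(\kappa(t))$ by \eqref{E:shadow}. So $t=O(\Norm y+1)$, and (a) follows.

For (b), let $x$ be the last point of $\gamma$ within $B$ of $\eta[0,t]$. Let $x'$ be the first point,
from $x$ on, within $B$ of $\eta[t,T]$. These points are within $B$ of some $\eta(s)$ and $\eta(t')$
with $s\le t\le t'\le T$, and the claim applies to the subpath between them. So $t'-s=O(\kappa(t'))$.
This gives $t'=O(t+1)$, and hence $d(\eta(t),x)\le t-s+B=O(\kappa(t))$.

Since $\Norm{\eta(n)}\to\infty$, geodesics $[\go,\eta(n)]$ converge along a subsequence to a geodesic
ray $b$. Statements (a) and (b) for $k=1$ pass to the limit:
\begin{equation}\label{E:track}
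d(b(u),\eta)=O(\kappa(u)),\qquad d(\eta(t),b)=O(\kappa(t)).
\end{equation}
Combining this with (a), we find constants $M(k)$ such that every $k$--path ending on $\eta$ lies in
$\calN_\kappa(b,M(k))$.

We verify Definition~\ref{D:Morse} with $m_b(q,Q)=\max(k,M(3k))$, where $k=\max(1,q,Q)$. Let $r$ and
$\kappa'$ be given. By \eqref{E:track}, a point of norm $R$ within $\kappa'(R)$ of $b$ is within
$\kappa'(R)+O(\kappa(R))$ of $\eta$, with a constant independent of $q$ and $Q$. Choose $R\ge2r$ so that
this bound is less than $R/4$. Let $\beta$ be a $(q,Q)$--quasi-geodesic ray with
$d(\beta_R,b)\le\kappa'(R)$, and choose $\eta(T)$ within $R/4$ of $\beta_R$. Lemma~\ref{L:surgery}(1),
applied to $\beta|_R$ and $\eta(T)$, gives a $3k$--path that ends on $\eta$ and begins with
$\beta|_{R/2}$. Hence $\beta|_r\subset\calN_\kappa(b,M(3k))$.
\end{proof}

\subsection*{Sums of increments}
To check \eqref{E:shadow} for a sample path, we must control all sums of consecutive step lengths. The
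next lemma is a variant of the classical moment bounds for waiting times in a queue \cite{KW}.

\begin{lemma}\label{L:queue}
Let $v$ be a weight, and let $L_n>0$ be independent and identically distributed with
$A=2\,\EE V(L_1)<\infty$. Almost surely there is $C$ such that
\[
L_{i+1}+\dots+L_n\le A(n-i)+C\kappa_v(n)\qquad\text{for all }0\le i\le n.
\]
\end{lemma}

\begin{proof}
Put $U_n=\max_{0\le i\le n}\sum_{i<j\le n}(L_j-A)$, so that $U_0=0$ and $U_{n+1}=(U_n+L_{n+1}-A)^+$. We
must show $U_n=O(\kappa_v(n))$. Submultiplicativity gives $V(x+y)\le V(x)+v(x)V(y)$. Also, if $w\ge0$ and
$u=(w-A)^+$, then $V(u)+Av(u)\le V(w)+Av(0)$. Hence
\begin{equation}\label{E:drift}
V(U_{n+1})+Av(U_{n+1})\le V(U_n)+v(U_n)V(L_{n+1})+Av(0).
\end{equation}
By induction and independence, all terms are integrable. Take expectations and sum over $n<N$. Using
$v(U_0)\le v(U_N)$, we obtain $\sum_{n=1}^N\EE v(U_n)\le2Nv(0)$.

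Extend $(L_n)$ to an independent sequence indexed by $\ZZ$, and define $U_n^*\ge U_n$ like $U_n$, but with
a supremum over all integers $i\le n$. The variable $U_n$ has the law of
$\max_{-n\le i\le0}\sum_{i<j\le0}(L_j-A)$, which increases to $U_0^*$. So $\EE v(U_0^*)\le2v(0)$ by
monotone convergence. The stationary sequence $v(U_j^*)V(L_{j+1})$ is therefore integrable. By
\eqref{E:drift} and the ergodic theorem, almost surely
\[
V(U_n)\le\sum_{0\le j<n}v(U_j^*)V(L_{j+1})=O(n).
\]
Since $V^{-1}$ is concave, $U_n=O(\kappa_v(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Put $t_n=\sum_{j=1}^n(|g_j|+1)$. Let $\eta(t_n)=w_n$, and let $\eta$ run along a geodesic at constant speed
on each $[t_n,t_{n+1}]$. Then $\eta$ is $1$--Lipschitz. Lemma~\ref{L:queue} applies to
$L_j=\epsilon(|g_j|+1)$, because $V(L_j)\le V(\epsilon)+v(\epsilon)V(\epsilon|g_j|)$. So there is $A'$ such
that almost surely, for all $i\le n$,
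\begin{equation}\label{E:upper}
t_n-t_i\le A'(n-i)+O(\kappa(n)).
\end{equation}
By Theorem~\ref{T:known}(1), the event $d_Y(w_i,w_n)\le a(n-i)$ has probability at most $n^{-3}$ when
$a(n-i)\ge3\log n$. By the Borel--Cantelli lemma, almost surely, for all $i\le n$,
\[
d_Y(w_i,w_n)\ge a(n-i)-O(\log(n+2)).
\]
We have $\log(n+2)=O(\kappa(n))$, since $v(t)\le v(1)^{t+1}$. Therefore
\[
d_Y(w_i,w_n)\ge (a/A')(t_n-t_i)-O(\kappa(n)).
\]
Now $t_{n+1}-t_n=O(\kappa(n))$ by \eqref{E:upper}, and $n\le t_n$. So $\eta$ satisfies \eqref{E:shadow}.
Theorem~\ref{T:shadow} gives a $\kappa$--Morse geodesic ray $b$ with $d(w_n,b)=O(\kappa(t_n))$, which is
$O(\kappa(n))$ because $t_n=O(n)$. The group $G$ contains a non-abelian free group, and $\mu$ has finite first
moment since $V(t)\ge t$. So Theorem~\ref{T:criterion} identifies the Poisson boundary.

For (1) and (2), take $v(t)=e^t$ and $v(t)=(1+t)^{p-1}$. Changing $\kappa$ by a bounded factor does not affect
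\eqref{E:shadow}. For (3), use dominated convergence to choose $r_j\ge2^j$ with
$\EE\big[|g_1|\min(1,|g_1|/r_j)\big]\le2^{-j}$, and put $v(t)=1+\sum_{j\ge1}\min(1,t/r_j)$. As $v-1$ is
subadditive, $v$ is a weight. As $V(t)\le tv(t)$, we have $\EE V(|g_1|)<\infty$.
\end{proof}

\section{Random walks with finite logarithmic moment}

\begin{definition}\label{D:contr}
An element $h$ of a finitely generated group $G$ is a \emph{weakly contracting WPD element} if it is loxodromic
and WPD for a non-elementary action on a separable geodesic hyperbolic space $Y$, and there is $C_1$ with the
following property. Whenever $x,x'\in G$ satisfy $d(x,x')\le d(x,\langle h\rangle)/C_1$, the points of
$\langle h\rangle y_0$ nearest to $xy_0$ and to $x'y_0$ are within $C_1$ of each other.
\end{definition}

Pseudo-Anosov mapping classes have this property, with $Y$ the curve graph, by \cite{BF1} and
\cite[Theorem 4.2]{DR}. Next, suppose that $G$ is not virtually cyclic and acts geometrically on a proper geodesic
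space $Z$. Suppose that an orbit of $h$ is a quasi-geodesic onto which disjoint balls have uniformly bounded
nearest-point projections. Rank-one isometries of proper CAT(0) spaces are of this kind \cite{BF2}. By
\cite[Theorems A, B and H]{BBF}, $G$ acts on a quasi-tree $Y$ in which $h$ is loxodromic and WPD, and in which
projections to the orbit of $h$ agree, up to bounded error, with those in $Z$. Since the orbit map $G\to Z$ is a
quasi-isometry, $h$ satisfies Definition~\ref{D:contr}. This accounts for the examples in Theorem~\ref{T:D}.

From now on, let $G$, $h$ and $\mu$ be as in Theorem~\ref{T:D}. Contraction gives a linear form of geometric
separation.

\begin{lemma}\label{L:linear}
For every $\epsilon>0$ there are $N$ and $C_2$ such that, if $x,x'\in G$ and a geodesic $[xy_0,x'y_0]$ passes within
$\epsilon$ of both $y_0$ and $h^Ny_0$, then $|x|\le C_2\,d(x,x')$.
\end{lemma}

\begin{proof}
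Choose $N$ with $d_Y(1,h^N)>C_1+4\epsilon$. Then $x\ne x'$. The distances of $xy_0$ and $x'y_0$ to
$\langle h\rangle y_0$ add up to at most $d_Y(x,x')-d_Y(1,h^N)+4\epsilon$. So their nearest points are more than $C_1$
apart. Hence $d(x,h^j)\le C_1d(x,x')$ for some $j$, and then $d_Y(1,h^j)\le\epsilon+(1+C_1)d(x,x')$. As $h$ is
loxodromic, $|h^j|$ is at most a constant times $d_Y(1,h^j)$. Now use $|x|\le|h^j|+d(x,h^j)$ and $d(x,x')\ge1$.
\end{proof}

\begin{proposition}\label{P:bottleneck}
For almost every sample path and every $k\ge1$, the following hold.
\begin{enumerate}
\item There are $M$ and infinitely many $n$ such that, for all $J$ large in terms of $n$, every $k$--path ending at
$w_J$ passes within $M$ of $w_n$.
\item For every $H'$ there is $r$ such that, for all large $J$, every point $x$ of norm at least $r$ on a $k$--path
ending at $w_J$ satisfies $(x\cdot w_J)\ge H'$.
\end{enumerate}
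\end{proposition}

\begin{proof}
It suffices to prove both statements for the vertices of $\lambda$--tame edge paths, for each integer $\lambda$.

\smallskip\noindent\emph{Good times.}
Let $\omega=(g_n)_{n\in\ZZ}$ be two-sided, with $w_0=1$ and $w_n=w_{n-1}g_n$ for all $n$. Let $\Theta$ be the shift of
increments, so that $w_j(\Theta^n\omega)=w_n^{-1}w_{n+j}$.

Let $h^\pm\in\partial Y$ be the fixed points of $h$. By stability of quasi-geodesics there is $\epsilon_0$ with the
following property: for each $N$ there are neighbourhoods $O^\pm$ of $h^\pm$ in $Y\cup\partial Y$ such that every
geodesic segment from $O^-$ to $O^+$ passes within $\epsilon_0$ of $y_0$ and $h^Ny_0$. Take $N$ and $C_2$ from
Lemma~\ref{L:linear} for $\epsilon=\epsilon_0+\delta$. Put $H=d_Y(1,h^N)+\epsilon_0+3\delta$, and shrink $O^\pm$ so that
they miss $B(y_0,5H)$.

By Theorem~\ref{T:known}(2), the independent walks $w_jy_0$ and $w_{-j}y_0$ converge to $\partial Y$ as $j\to\infty$. The
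laws of their limits are non-atomic, and their supports are $G$--invariant because $\mu$ is generating. So both
supports contain $h^\pm$. Hence, for some integer $\tau\ge1$, the event
\[
E=\{w_jy_0\in O^+\text{ and }w_{-j}y_0\in O^-\text{ for all }j\ge\tau\}
\]
has positive probability. Call $n\in\tau\ZZ$ \emph{good} if $\Theta^n\omega\in E$, and list the good times as
$\dots<n_0\le0<n_1<\cdots$. By the ergodic theorem, $n_i=O(|i|+1)$ almost surely.

Put $u_n=d_Y(1,w_n)$. If $n>0$ is good and $J\ge n+\tau$, then every geodesic $[y_0,w_Jy_0]$ passes within $\epsilon_0$ of
$w_ny_0$ and $w_nh^Ny_0$. Moreover
\begin{equation}\label{E:gap}
u_n\ge5H,\qquad u_J\ge u_n+d_Y(w_n,w_J)-2\epsilon_0\ge u_n+3H.
\end{equation}

\smallskip\noindent\emph{Crossing points.}
Fix $J$, and let $n_1,\dots,n_P$ be the good times in $[\tau,J-\tau]$. Let $\sigma$ be a geodesic from $y_0$ to $w_Jy_0$,
and let $\gamma$ be a $\lambda$--tame edge path from $1$ to $w_J$. For $1\le i\le P$, put $z_i=w_{n_i}$ and let $x_i$ be the
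last vertex of $\gamma$ with $f_\sigma\le u_{n_i}-H$. Put $x_i=z_i=1$ for $i\le0$, and $x_i=z_i=w_J$ for $i>P$. By
\eqref{E:gap}, the $x_i$ exist and occur in order along $\gamma$. For $1\le i\le P$, the vertex $x_i$ is not the last one
of $\gamma$, so (Y1) gives $f_\sigma(x_i)\ge u_{n_i}-H-2\delta$. With \eqref{E:gap} this yields
\[
f_\sigma(x_i)\le u_{n_i}-H,\qquad f_\sigma(x_{i+1})\ge u_{n_i}+H\qquad(1\le i\le P).
\]
The points of $\sigma$ within $\epsilon_0$ of $z_iy_0$ or $z_ih^Ny_0$ have parameters within $H-3\delta$ of $u_{n_i}$. By
(Y2), a geodesic $[x_iy_0,x_{i+1}y_0]$ passes within $\epsilon$ of $z_iy_0$ and $z_ih^Ny_0$. Translating by $z_i^{-1}$ and
applying Lemma~\ref{L:linear}, we get
\begin{equation}\label{E:cost}
\Delta_i:=d(x_i,z_i)\le C_2\,d(x_i,x_{i+1}).
\end{equation}
This also holds for the other indices $i$, where $\Delta_i=0$.

\smallskip\noindent\emph{A recursion.}
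For $j\ge1$ put $R_j(\omega)=1+\sum_{n_{-j}<l\le n_{j+1}}|g_l|$. Fix $1\le i\le P$. Since
$J<n_{P+1}+\tau\le n_{P+2}$, we have $d(z_{i-j},z_{i+j})+1\le R_j(\Theta^{n_i}\omega)$. Put
$\Sigma_j=\sum_{|l-i|<j}\Delta_l$ and $\Lambda=C_2\lambda$. By \eqref{E:cost} and tameness,
\[
\Sigma_j\le\Lambda\big(d(x_{i-j},x_{i+j})+1\big)
\le\Lambda\big(\Sigma_{j+1}-\Sigma_j+R_j(\Theta^{n_i}\omega)\big).
\]
That is, $\Sigma_j\le\theta\big(\Sigma_{j+1}+R_j(\Theta^{n_i}\omega)\big)$, where $\theta=\Lambda/(\Lambda+1)<1$. The
sequence $\Sigma_j$ is eventually constant, so iteration gives
\[
\Delta_i=\Sigma_1\le W(\Theta^{n_i}\omega),\qquad\text{where }W=\sum_{j\ge1}\theta^jR_j .
\]
This bound does not depend on $J$ or $\gamma$.

The logarithmic moment and the Borel--Cantelli lemma give $\log(1+|g_l|)=o(|l|)$ almost surely. So $R_j=e^{o(j)}$ and
$W<\infty$ almost surely. Choose $M$ with $\PP(E\cap\{W\le M\})>0$. By the ergodic theorem, almost surely infinitely many
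$i\ge1$ satisfy $W(\Theta^{n_i}\omega)\le M$. For such $i$ and all $J\ge n_i+\tau$, we have $d(x_i,w_{n_i})\le M$. This
proves (1).

For the same $i$ and $J$, tameness shows that a vertex $x$ of $\gamma$ with $\Norm x>\lambda(\Norm{w_{n_i}}+M+1)$ comes
after $x_i$. Then $f_\sigma(x)>u_{n_i}-H$, so $(x\cdot w_J)\ge u_{n_i}-H-\delta$ by (Y3). As $u_{n_i}\to\infty$, this
proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:D}]
Consider sample paths that satisfy Proposition~\ref{P:bottleneck} and converge to $\partial Y$. They have
$\Norm{w_n}\to\infty$. Given $k$, choose $n$ as in part (1) with $\Norm{w_n}\ge k\max(1,M)$. Then $w_J\in\calS_k(w_n)$ for
all large $J$. So $(w_J)$ converges to a point $\xi\in\pb X$.

Suppose two such paths $(w_J)$ and $(w_J')$ have the same limit in $\pb X$. We show that they have the same limit in
$\partial Y$. Fix $r$. For large $J$ we have $\gp{w_J}{w_J'}>\max(6,2r)$. So there is $z$ with $\Norm z\ge2r$ such that
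geodesics $[\go,w_J]$ and $\gamma'=[\go,w_J']$ both meet $B(z,\Norm z/6)$. It follows that
$d(w_J,\gamma')\le\Norm{w_J}-\Norm z/2$. By Lemma~\ref{L:surgery}(1), a point $x$ of $\gamma'$ nearest to $w_J$ has norm at
least $r$ and lies on a $3$--path ending at $w_J$. It also lies on a $1$--path ending at $w_J'$. By
Proposition~\ref{P:bottleneck}(2), both $(x\cdot w_J)$ and $(x\cdot w_J')$ exceed any given bound once $r$, and then $J$, are
large. By hyperbolicity $(w_J\cdot w_J')\to\infty$, as required.

The limit $\xi$ is a measurable, $G$--equivariant function of the sample path, invariant under the time shift. It takes
values in a complete separable metric space, so it defines a measurable partition of the path space. We have shown that,
on a set of full measure, this partition refines the one defined by the limit in $\partial Y$. If $\mu$ has finite entropy,
the latter generates the invariant $\sigma$--algebra by Theorem~\ref{T:known}(3). Hence so does $\xi$.
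\end{proof}

\section{Examples}

\subsection*{A tree of flats}
We use the main example of \cite{QR},
\[
G=\ZZ^2*\ZZ=\langle\mathsf a,\mathsf b,\mathsf c\mid[\mathsf a,\mathsf b]\rangle .
\]
Its Cayley graph is made of square grids joined by separating edges labelled $\mathsf c$. Let $Z$ be a random positive
integer with $\EE\log Z<\infty$. Let $\mu$ be the average of the law of $\mathsf a^Z$ and the uniform measure on
$\{\mathsf a^{\pm1},\mathsf b^{\pm1},\mathsf c^{\pm1}\}$. By Theorem~\ref{T:D}, the walk converges to a random point
$\xi\in\pb G$. We regard each $\pka G$ as a subset of $\pb G$.

\begin{proposition}\label{P:sharp}
\begin{enumerate}
\item If $\EE Z<\infty$ and $\EE V(\epsilon Z)=\infty$ for all $\epsilon>0$, then almost surely
$\xi\notin\partial_{\kappa_v}G$.
\item If $Z=1$ and $\kappa(t)=o(\log t)$, then almost surely $\xi\notin\pka G$.
\item If $\PP(Z\ge j)=j^{-p}$ with $0<p<1$, then $\pb G$ is a model for the Poisson boundary, but almost surely
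$\xi\notin\bigcup_\kappa\pka G$.
\end{enumerate}
\end{proposition}

Part (2) reflects the known logarithmic size of excursions \cite{ST}.

\begin{proof}
Put $\ell_n=|g_1|+\dots+|g_n|$. At time $n$, let $e=-1$ if the normal form of $w_n$ ends in $\mathsf c^{-1}$, and $e=1$
otherwise. An \emph{attempt of length $j$} occurs at time $n$ if the next increments are $\mathsf c^e$, then positive powers
of $\mathsf a$ with product $\mathsf a^j$, then $\mathsf c$. Put $x=w_n\mathsf c^e$. The attempt \emph{succeeds} if the walk
never returns to $x\mathsf a^j$ afterwards. In that case it stays beyond the edge $[x\mathsf a^j,x\mathsf a^j\mathsf c]$
forever.

Given the past, a completed attempt succeeds with the probability that the walk from $1$ never visits $\mathsf c^{-1}$. This
is positive. Otherwise, by symmetry, $\mathsf c$ would also be visited almost surely, and the walk would be recurrent, which
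is impossible on a non-amenable group. So, by L\'evy's zero-one law, any infinite sequence of attempts completed at stopping
times almost surely contains infinitely many successes.

Suppose $\xi=\iota[b]$ for a $\kappa$--Morse geodesic ray $b$, and consider a successful attempt. Since
$\gp{w_J}{b(J)}\to\infty$, there are points of $b$ and of $[\go,w_J]$, of arbitrarily large norm, whose distance is a small
fraction of their norms. Such points lie on the same side of the edge $[x\mathsf a^j,x\mathsf a^j\mathsf c]$. Hence $b$ crosses
this edge and contains the straight segment from $x$ to $x\mathsf a^j$. Replace this segment by the other three sides of the
square with corners $x$, $x\mathsf b^j$, $x\mathsf b^j\mathsf a^j$ and $x\mathsf a^j$. The result is a $(3,0)$--quasi-geodesic ray
in $[b]$, and $d(x\mathsf b^j,b)=j$. By \eqref{E:class}, $j\le m_b(3,0)\,\kappa(\ell_n+1+j)$. By sublinearity $j=O(\ell_n+1)$, so
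\begin{equation}\label{E:necessary}
j=O(\kappa(\ell_n))\quad\text{uniformly over all successful attempts.}
\end{equation}
In each case we contradict \eqref{E:necessary}, using the conditional Borel--Cantelli lemma to produce infinitely many long
attempts.

(1) Let $\kappa=\kappa_v$. The hypothesis gives $\sum_n\PP(Z>C\kappa(n))=\infty$ for every $C$. At a time $n$ divisible by $3$, an
attempt of length greater than $C\kappa(n)$, made in three steps, has conditional probability at least $\PP(Z>C\kappa(n))/288$. So
infinitely many occur, for every integer $C$. As $\ell_n=O(n)$, this contradicts \eqref{E:necessary}.

(2) At time $n=i^2$, $i\ge2$, an attempt of length $\lfloor\log_2i\rfloor$ has conditional probability at least $1/(144i)$. These
attempts use disjoint time intervals, so infinitely many occur. As $\ell_n=n$, this contradicts \eqref{E:necessary}.

(3) The measure has finite entropy, so Theorem~\ref{T:D} gives the first assertion. We have
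\[
\PP(\ell_n>t)\le n\,\EE\min(|g_1|,t)/t=O(nt^{-p}).
\]
So $\liminf\ell_n/n^{1/p}$ is finite with positive probability, hence almost surely by Kolmogorov's zero-one law. Since $\ell_n$ is
increasing, it follows that $\sum_n(\ell_{3n}+1)^{-p}=\infty$. At a time $n$ divisible by $3$, an attempt of length greater than
$\ell_n$, made in three steps, has conditional probability at least $(\ell_n+1)^{-p}/288$. So infinitely many occur, and this
contradicts \eqref{E:necessary} for all sublinear $\kappa$ at once.
\end{proof}

\begin{thebibliography}{CFFT}
\bibitem[Bai]{Baik} H. Baik, \emph{Uniform perfectness and centers in sublinearly Morse boundaries}, arXiv:2602.14673.
\bibitem[BBF]{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem[BF1]{BF1} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).
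\bibitem[BF2]{BF2} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009).
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CM]{CM} C. Cashen and J. Mackay, \emph{A metrizable topology on the contracting boundary of a group}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[CFFT]{CFFT} K. Chawla, B. Forghani, J. Frisch and G. Tiozzo, \emph{The Poisson boundary of hyperbolic groups without moment conditions}, arXiv:2209.02114.
\bibitem[Cho]{Choi} I. Choi, \emph{Random walks and contracting elements}, I (arXiv:2207.06597) and IV (\emph{Sublinearly Morse boundary}).
\bibitem[DY]{DY} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.
\bibitem[DR]{DR} M. Duchin and K. Rafi, \emph{Divergence of geodesics in Teichm\"uller space and the mapping class group}, Geom. Funct. Anal. 19 (2009).
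\bibitem[DZ]{DZ} M. Durham and A. Zalloum, \emph{The geometry of genericity in mapping class groups and Teichm\"uller spaces via CAT(0) cube complexes}, preprint, 2022.
\bibitem[Fri]{Frink} A. H. Frink, \emph{Distance functions and the metrization problem}, Bull. Amer. Math. Soc. 43 (1937).
\bibitem[GQR]{GQR} I. Gekhtman, Y. Qing and K. Rafi, \emph{Genericity of sublinearly Morse directions in CAT(0) spaces and the Teichm\"uller space}, arXiv:2208.04778.
\bibitem[Gou]{Gou} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022).
\bibitem[KW]{KW} J. Kiefer and J. Wolfowitz, \emph{On the characteristics of the general queueing process, with applications to random walk}, Ann. Math. Statist. 27 (1956).
\bibitem[MT]{MT} J. Maher and G. Tiozzo, \emph{Random walks on weakly hyperbolic groups}, J. Reine Angew. Math. 742 (2018).
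\bibitem[MS]{MS} P. Mathieu and A. Sisto, \emph{Deviation inequalities for random walks}, Duke Math. J. 169 (2020).
\bibitem[NQ]{NQ} H. T. Nguyen and Y. Qing, \emph{Sublinearly Morse boundary of CAT(0) admissible groups}, arXiv:2203.00935.
\bibitem[Osi]{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[QR1]{QR} Y. Qing and K. Rafi, \emph{Sublinearly Morse boundary I: CAT(0) spaces}, with an appendix by Y. Qing and G. Tiozzo, Adv. Math. 404 (2022), 108442.
\bibitem[QR2]{QR2} Y. Qing and K. Rafi, \emph{The quasi-redirecting boundary}, arXiv:2406.16794.
\bibitem[QRT]{QRT} Y. Qing, K. Rafi and G. Tiozzo, \emph{Sublinearly Morse boundary, II: Proper geodesic spaces}, Geom. Topol. 28 (2024), 1829--1889; arXiv:2011.03481.
\bibitem[Sis]{Sisto} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
\bibitem[ST]{ST} A. Sisto and S. Taylor, \emph{Largest projections for random walks and shortest curves in random mapping tori}, Math. Res. Lett. 26 (2019).
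\end{thebibliography}
\end{document}
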